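\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sg}{\varsigma}
\newcommand{\step}[1]{\paragraph{\textmd{\textit{#1}}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{An Onsager theorem for the Kirchhoff equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact Sobolev regularity at which weak solutions to the Kirchhoff equation conserve energy. Every weak solution that is bounded in $H^{7/6}\times H^{1/6}$ satisfies the energy equality. For every $s<7/6$ there are weak solutions, continuous in $H^{s}\times H^{s-1}$, that violate it. This holds in every bounded domain, and for every positive nonlinearity of class $C^{3}$ outside Pohozaev's family. For Kirchhoff's own nonlinearity the counterexamples can be global in time, and on any bounded time interval their initial data are dense.

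Conservation follows from an exact formula for the energy flux, which turns out to be cubic. The counterexamples are infinite chains of modes, each locked in resonance with the next one. Their tension is H\"older continuous with any prescribed exponent below $1/3$.

\bigskip

\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35L90, 35L72, 35D30, 35B34.
\end{abstract}

\section{Introduction}

Given a positive self-adjoint operator $A$ on a real Hilbert space $H$, and a function $m:[0,+\infty)\to(0,+\infty)$, we study the Kirchhoff equation
\begin{equation}
u''(t)+m\left(|A^{1/2}u(t)|^{2}\right)Au(t)=0.
\label{K}
\end{equation}
The model case is the Dirichlet Laplacian in a bounded open set with $m(\sigma)=1+\sigma$. In dimension one this describes a vibrating string, and the coefficient of $Au$ is its tension. The energy of a solution is
\begin{equation}
E(t):=|u'(t)|^{2}+M\left(|A^{1/2}u(t)|^{2}\right),
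\qquad
M(\sigma):=\int_{0}^{\sigma}m(r)\,dr.
\label{energy}
\end{equation}
We measure regularity in the spaces $\HH^{s}:=D(A^{s/2})\times D(A^{(s-1)/2})$, the abstract version of $H^{s}\times H^{s-1}$. Both the energy and the notion of weak solution make sense in $\HH^{1}$.

The classical local theory requires $s\geq 3/2$ (see~\cite{Bernstein,AP}). Below that level, Ghisi and Gobbino~\cite{GG} found global solutions in $\HH^{1}$ for data with large spectral gaps, and Martinez~\cite{Martinez} found local solutions for data in $\HH^{5/4}$ with small energy. Campos, Killip and Visan~\cite{CKV} obtained global solutions for all data in $\HH^{1}$ when $m(\sigma)=(a+b\sigma)^{-2}$. These special nonlinearities were singled out by Pohozaev~\cite{Pohozaev}, and they admit infinitely many conservation laws~\cite{BM}.

All these solutions are constructed as limits of regular ones. At the end of~\cite{GG}, Ghisi and Gobbino ask whether an \emph{arbitrary} weak solution conserves energy, and whether it must agree with a strong solution that has the same data. They point out that the energy equality is clear in $\HH^{3/2}$. We are not aware of any published counterexample, nor of a criterion below $\HH^{3/2}$ that covers all weak solutions.

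\step{Onsager's problem}

For the Euler equations, Onsager~\cite{Onsager} predicted that conservation of energy holds above the H\"older exponent $1/3$ and fails below it. The first half was proved by estimating the energy flux through high frequencies~\cite{CET,CCFS}, and the second half by convex integration~\cite{Isett}. The same threshold appears in dyadic models~\cite{CFP}.

Let us try the same count for (\ref{K}). If the frequencies above $\Lambda$ carry energy $\Lambda^{-\alpha}$, which corresponds to $s=1+\alpha/2$, a direct estimate bounds the flux through $\Lambda$ by $\Lambda^{1-2\alpha}$. This suggests the threshold $s=5/4$. However, the quadratic part of the flux is essentially a time derivative. What is left has size $\Lambda^{1-3\alpha}$, and this points to $\alpha=1/3$, namely $s=7/6$.

\step{Our contribution}

We prove that $7/6$ is the true threshold, and we decide the endpoint. For every $m$ of class $C^{3}$ outside Pohozaev's family, \emph{all weak solutions bounded in $\HH^{s}$ conserve energy if and only if $s\geq 7/6$} (Theorem~\ref{thm:main}). The exception is real: in Pohozaev's family conservation persists below $7/6$ (Remark~\ref{rmk:Poh}).

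When $m(\sigma)=1+\sigma$, the non-conservative solutions approximate every solution with finitely many modes, of any size and on any bounded time interval. We also obtain global solutions that lose energy, although there is no damping and no external force (Theorem~\ref{thm:flex}). On the positive side, weak-strong uniqueness holds among solutions bounded in $\HH^{7/6}$ (Corollary~\ref{cor:ws}).

\step{Overview of the technique}

Both halves depend on the function
\begin{equation}
W(\sigma):=m(\sigma)^{-1/2},
\nonumber
\end{equation}
which is affine exactly in Pohozaev's case. We start from the high-frequency Hamiltonian of~\cite{GG}, multiply it by $W$, and add a quadratic correction. Corrections of this kind appear in~\cite{Martinez}, and with resolvent weights in~\cite{CKV}. The outcome is an exact identity in which the flux is cubic and, at leading order, proportional to $W''$. The identity contains the unknown function $E$, which a priori is merely continuous. A bootstrap in the style of Young's integral~\cite{Young} shows that $E$ is H\"older continuous, and then that it is constant.

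For the counterexamples we do not use convex integration. We excite one mode near each frequency $2^{j}$, with energy of order $2^{-\alpha j}$. The frequency of a mode depends on its own energy, and we tune the energies so that each mode oscillates exactly twice as fast as the previous one. Consecutive modes then interact through the three-wave resonance found by Baldi and Haus~\cite{BH}, which was used for finitely many modes in~\cite{BGGH}. The reduced system is an infinite chain of coupled pendulums. When $\alpha<1/3$ it has a uniformly hyperbolic equilibrium, and a topological argument gives true solutions that stay close to it.

In order to remain in resonance, the energy of each mode must follow the variations of $1/|W'|$ along the solution. The energy needed for this is exchanged with infinite frequency.

\step{Structure of the paper}

Section~\ref{sec:statements} contains the statements. In section~\ref{sec:flux} we prove the flux identity and the bootstrap lemma. Section~\ref{sec:rigid} deals with conservation, and section~\ref{sec:flex} with its failure. In section~\ref{sec:final} we discuss the limits of the method.

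\section{Statements}\label{sec:statements}

We assume that $H$ has an orthonormal basis $\{e_{i}\}_{i\geq 1}$ with $Ae_{i}=\mu_{i}^{2}e_{i}$, where the \emph{frequencies} $\mu_{i}$ are positive, nondecreasing and unbounded. The function $m$ is always positive. For the counterexamples we also need that
\begin{equation}
\mu_{i+1}-\mu_{i}=O\left(\mu_{i}^{2/3}\right).
\label{hp:gaps}
\end{equation}
For the Dirichlet Laplacian in any bounded open set these gaps are even bounded. Indeed, if $\psi(x)=\psi_{0}(x)\cos(\ell x_{1})$ with a fixed test function $\psi_{0}\neq 0$, then $|(A-\ell^{2})\psi|\leq C\ell|\psi|$ for large $\ell$, and hence some frequency lies within distance $C$ of $\ell$.

We use the same weak solutions as in~\cite{GG}.

\begin{defn}[Weak solutions]
A \emph{weak solution} on a time interval is a function $u$, continuous with values in $D(A^{1/2})$ and of class $C^{1}$ with values in $H$, whose components $v_{i}:=\langle u,e_{i}\rangle$ are of class $C^{2}$ and solve
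\begin{equation}
v_{i}''+c(t)\mu_{i}^{2}v_{i}=0,
\qquad\text{where}\quad
c(t):=m(\sigma(t)),\quad\sigma(t):=|A^{1/2}u(t)|^{2}.
\nonumber
\end{equation}
We say that $u$ is bounded (or continuous) in $\HH^{s}$ if the pair $(u,u')$ is. Given $\alpha\in(0,1)$, we say that $u$ is \emph{$\alpha$-regular} if
\begin{equation}
\sum_{\mu_{i}\geq\Lambda}\left(v_{i}'(t)^{2}+\mu_{i}^{2}v_{i}(t)^{2}\right)\leq C\Lambda^{-\alpha}
\qquad\text{for all $t$ and all $\Lambda>0$.}
\nonumber
\end{equation}
\end{defn}

An $\alpha$-regular solution is continuous in $\HH^{s}$ for every $s<1+\alpha/2$. Moreover $\sigma$ is H\"older continuous with exponent $\alpha$, because the frequencies below $\Lambda$ contribute to $\sigma$ a function with derivative $O(\Lambda^{1-\alpha})$. The same is then true for the tension.

\begin{thm}[The threshold]\label{thm:main}
Assume that (\ref{hp:gaps}) holds, that $m$ is of class $C^{3}$, and that $m^{-1/2}$ is not affine. For $s\geq 1$ the following are equivalent.
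\begin{itemize}
\item For every $T>0$, every weak solution on $[0,T]$ that is bounded in $\HH^{s}$ has constant energy.
\item $s\geq 7/6$.
\end{itemize}
\end{thm}

The two implications come from the following more precise results.

\begin{thm}[Conservation of energy]\label{thm:rigid}
If $m$ is of class $C^{2}$, then every weak solution on $[0,T]$ that is bounded in $\HH^{7/6}$ has constant energy.
\end{thm}

\begin{thm}[Failure of conservation]\label{thm:flex}
Assume that (\ref{hp:gaps}) holds and that $m$ is of class $C^{3}$. Let $\alpha\in[3/10,1/3)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item Let $\bar u$ be a solution on $[0,T]$ with finitely many nonzero components, and let $\bar\sigma:=|A^{1/2}\bar u|^{2}$. Assume that $W'$ and $W''$ do not vanish on the range of $\bar\sigma$. Near this range, let $G$ be a primitive of $\sqrt{m}\cdot(4/|W'|)'$, so that $G$ is strictly monotone.

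Then there exist $\alpha$-regular weak solutions $u_{n}$ on $[0,T]$, and positive numbers $\mathcal{A}_{n}\to 0$, such that $u_{n}\to\bar u$ in $\HH^{s}$ for every $s<1+\alpha/2$, and the energies $E_{n}$ satisfy
\begin{equation}
\frac{E_{n}(t)-E_{n}(0)}{\mathcal{A}_{n}}\to G(\bar\sigma(t))-G(\bar\sigma(0)).
\label{th:profile}
\end{equation}
Both limits are uniform on $[0,T]$.

\item If $W'(0)\neq 0$ and $W''(0)\neq 0$, there exist $\alpha$-regular weak solutions on $[0,+\infty)$, with arbitrarily small energy, such that
\begin{equation}
E(t)\leq E(0)\quad\forall t\geq 0
\qquad\text{and}\qquad
\sup_{t\geq 1}E(t)<E(0).
\nonumber
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $s\geq 7/6$ we apply Theorem~\ref{thm:rigid}. Otherwise we choose $\alpha\in[3/10,1/3)$ with $s<1+\alpha/2$. Since $W$ is not affine, there is $\sigma_{0}>0$ with $W'(\sigma_{0})W''(\sigma_{0})\neq 0$. We take a solution $\bar u$ with one component such that $\bar\sigma(0)=\sigma_{0}$ and $\bar\sigma'(0)\neq 0$. Statement~(1) applies if $T$ is small, and the limit in (\ref{th:profile}) is not identically zero.
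\end{proof}

\begin{rmk}[Kirchhoff's nonlinearity]
If $m(\sigma)=1+\sigma$, then $W'$ and $W''$ never vanish, and we can take $G=12M$. Hence (2) applies, and (1) applies to every $\bar u$ and every $T$. The data with finitely many components and $\bar\sigma'(0)\neq 0$ are dense. Therefore, for every $T>0$ and $s\in[1,7/6)$, a dense set of data in $\HH^{s}$ admits a weak solution on $[0,T]$ that is continuous in $\HH^{s}$ and has non-constant energy.
\end{rmk}

\begin{cor}[Weak-strong uniqueness]\label{cor:ws}
Let $m$ be of class $C^{2}$. Let $u$ and $v$ be weak solutions on $[0,T]$ with the same initial data. If $u$ is continuous in $\HH^{2}$ and $v$ is bounded in $\HH^{7/6}$, then $u=v$.
\end{cor}

\section{The energy flux}\label{sec:flux}

When $E$ is continuous and $w$ is of class $C^{1}$, we set
\begin{equation}
\int_{t_{1}}^{t_{2}}w\,dE:=w(t_{2})E(t_{2})-w(t_{1})E(t_{1})-\int_{t_{1}}^{t_{2}}w'E\,dt.
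\nonumber
\end{equation}
This is linear in $w$ and additive with respect to the interval. We also set
\begin{equation}
\Psi(X,r):=-W(X)\big[m(X+r)-m(X)\big]-W'(X)\big[r\,m(X+r)+M(X+r)-M(X)\big].
\nonumber
\end{equation}
Differentiating $mW^{2}=1$ we find $m'W+2mW'=0$ and $m''W+3m'W'+2mW''=0$. Thus Taylor's formula gives, for bounded $X\geq 0$ and $r\geq 0$,
\begin{equation}
\Psi=O(r^{2})\ \text{ if }m\in C^{2},
\qquad
\Psi=m(X)W''(X)r^{2}+O(r^{3})\ \text{ if }m\in C^{3}.
\label{Psi}
\end{equation}

In the next lemma, $X$ and $K^{-}$ stand for the low-frequency parts of $\sigma$ and of the kinetic energy, while $r$ and $K^{+}$ stand for the high-frequency parts.

\begin{lemma}[Flux identity]\label{lem:flux}
Let $m\in C^{2}$. Let $X\geq 0$, $K^{-}$, $Q$ be $C^{1}$ functions of time, and let $r\geq 0$, $K^{+}$, $f$ be continuous. Set $\sigma=X+r$, $c=m(\sigma)$ and $E=K^{-}+K^{+}+M(\sigma)$, and assume that
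\begin{equation}
(K^{-})'=-cX',
\qquad
X'\cdot(K^{+}-cr)=2Q'+f.
\label{hp:flux}
\end{equation}
Define $w:=W(X)$ and
\begin{align}
P&:=w\cdot\big(K^{+}+M(\sigma)-M(X)\big)-2W'(X)Q,
\nonumber\\
g&:=X'\cdot\big(2W''(X)Q+\Psi(X,r)\big)-W'(X)f.
\nonumber
\end{align}
Then
\begin{equation}
\int_{t_{1}}^{t_{2}}w\,dE=P(t_{2})-P(t_{1})+\int_{t_{1}}^{t_{2}}g\,dt.
\label{th:flux}
\end{equation}
\end{lemma}

\begin{proof}
Let $E^{-}:=K^{-}+M(X)$. The function $wE-P=wE^{-}+2W'(X)Q$ is of class $C^{1}$, and we must show that its derivative is $w'E+g$. From (\ref{hp:flux}) we get
\begin{align*}
w\cdot(E^{-})'&=-X'W(X)\big(c-m(X)\big),\\
w'E^{-}&=w'E-W'(X)(2Q'+f)-X'W'(X)\big(cr+M(\sigma)-M(X)\big).
\end{align*}
It is enough to add these two lines to $2W'(X)Q'+2W''(X)X'Q$.
\end{proof}

For a solution to $v''+c\lambda^{2}v=0$ we shall use the quantities $x:=\lambda^{2}v^{2}$, $y:=\lambda^{2}vv'$ and $z:=(v')^{2}$. They satisfy
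\begin{equation}
x'=2y,
\qquad
y'=\lambda^{2}(z-cx),
\qquad
z'=-2cy.
\label{xyz}
\end{equation}
Note that $c$ is never differentiated.

\begin{lemma}[Bootstrap]\label{lem:boot}
Let $E$ and $g_{n}$ be continuous on $[0,T]$, and let $w_{n}$ be of class $C^{1}$, for all integers $n\geq 0$. Assume that $|E|\leq C_{0}$, that $1/C_{0}\leq w_{n}\leq C_{0}$, and that
\begin{gather*}
|w_{n+1}-w_{n}|\leq C_{0}2^{-3n/10},
\qquad
|w_{n}'|\leq C_{0}2^{7n/10},
\qquad
|g_{n}|\leq C_{0}2^{n/10},
\\
\left|\int_{t_{1}}^{t_{2}}w_{n}\,dE\right|\leq C_{0}2^{-3n/10}+\int_{t_{1}}^{t_{2}}|g_{n}|\,dt
\qquad\text{for all }t_{1}<t_{2}.
\end{gather*}
Then $|E(t_{2})-E(t_{1})|\leq C|t_{2}-t_{1}|^{3/4}$, where $C$ depends only on $C_{0}$. If in addition $g_{n}\to 0$ in $L^{1}(0,T)$, then $E$ is constant.
\end{lemma}

\begin{proof}
Suppose that $E$ is H\"older continuous with exponent $\gamma\in[0,1)$, which is true for $\gamma=0$. On an interval $[t_{1},t_{2}]$ of length $h$, every $w$ of class $C^{1}$ satisfies
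\begin{equation}
\left|\int_{t_{1}}^{t_{2}}w\,dE-w(t_{2})\big(E(t_{2})-E(t_{1})\big)\right|
=\left|\int_{t_{1}}^{t_{2}}w'\cdot\big(E-E(t_{1})\big)\,dt\right|
\leq Ch^{1+\gamma}\sup|w'|.
\label{young}
\end{equation}
Let $h\leq 1$, and let $\ell$ be the least integer with $2^{-\ell}\leq h$. For $k\geq\ell$ we cut $[t_{1},t_{2}]$ into at most $2h2^{k}$ intervals of length at most $2^{-k}$. Applying (\ref{young}) to $w_{k+1}-w_{k}$ on each of them we obtain
\begin{equation}
\left|\int_{t_{1}}^{t_{2}}(w_{k+1}-w_{k})\,dE\right|\leq Ch\,2^{(7/10-\gamma)k}.
\nonumber
\end{equation}
Next we apply (\ref{young}) to $w_{\ell}$ on the whole interval, and we write $w_{\ell}=w_{n}-\sum_{k=\ell}^{n-1}(w_{k+1}-w_{k})$. For every $n\geq\ell$ this gives
\begin{equation}
|E(t_{2})-E(t_{1})|\leq C\left(h^{\gamma+3/10}+h\sum_{k=\ell}^{n-1}2^{(7/10-\gamma)k}+2^{-3n/10}+\int_{t_{1}}^{t_{2}}|g_{n}|\,dt\right).
\label{boot}
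\end{equation}
If $\gamma\leq 3/5$, the right-hand side is at most $C(h\,2^{(7/10-\gamma)n}+2^{-3n/10})$. We choose the least $n$ with $2^{-n}\leq h^{1/(1-\gamma)}$, and we find that $E$ is H\"older continuous with exponent $3/(10(1-\gamma))$. Four iterations yield the exponents $3/10$, $3/7$, $21/40$, $12/19$. The last one exceeds $3/5$, and one more iteration with $\gamma=3/5$ yields $3/4$.

Finally, if $g_{n}\to 0$ in $L^{1}$, we take $\gamma=3/4$ in (\ref{boot}) and let $n\to+\infty$. We get $|E(t_{2})-E(t_{1})|\leq Ch^{21/20}$, and therefore $E$ is constant.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid} and Corollary~\ref{cor:ws}}\label{sec:rigid}

\step{Conservation of energy}

Let $x_{i},y_{i},z_{i}$ be the quantities in (\ref{xyz}) for the $i$-th component. For $\Lambda=2^{n}$ we set $\chi_{i}:=\Lambda^{2}/(\Lambda^{2}+\mu_{i}^{2})$ and
\begin{equation}
X:=\sum\chi_{i}x_{i},\quad
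r:=\sum(1-\chi_{i})x_{i},\quad
K^{-}:=\sum\chi_{i}z_{i},\quad
K^{+}:=\sum(1-\chi_{i})z_{i}.
\nonumber
\end{equation}
The series $\sum(x_{i}+z_{i})$ converges uniformly, $2|y_{i}|\leq\mu_{i}(x_{i}+z_{i})$, and $\chi_{i}\mu_{i}^{2}=\Lambda^{2}(1-\chi_{i})$. We can thus differentiate term by term, and (\ref{xyz}) gives
\begin{equation}
(K^{-})'=-cX',
\qquad
X''=2\Lambda^{2}(K^{+}-cr).
\nonumber
\end{equation}
Hence (\ref{hp:flux}) holds with $Q=(X')^{2}/(8\Lambda^{2})$ and $f=0$. Let $w_{n}$, $P_{n}$, $g_{n}$ be the functions provided by Lemma~\ref{lem:flux}. With $\ell_{i}:=\mu_{i}/\Lambda$ we have
\begin{equation}
\Lambda^{1/3}(r+K^{+})+\Lambda^{-2/3}|X'|\leq
\sum_{i}\frac{\ell_{i}^{5/3}+\ell_{i}^{2/3}}{1+\ell_{i}^{2}}\,\mu_{i}^{1/3}(x_{i}+z_{i})=:B_{n}(t).
\nonumber
\end{equation}
By assumption $\sum\mu_{i}^{1/3}(x_{i}+z_{i})$ is bounded on $[0,T]$. So $B_{n}(t)$ is uniformly bounded, and it tends to $0$ for every $t$ by dominated convergence. Using (\ref{Psi}) we obtain
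\begin{equation}
|P_{n}|+|w_{n+1}-w_{n}|\leq C2^{-n/3},
\qquad
|w_{n}'|\leq C2^{2n/3},
\qquad
|g_{n}|\leq CB_{n}^{3}.
\nonumber
\end{equation}
By (\ref{th:flux}) all the assumptions of Lemma~\ref{lem:boot} are satisfied, and $g_{n}\to 0$ in $L^{1}$. Thus $E$ is constant.
\qed

\begin{rmk}[Pohozaev's family]\label{rmk:Poh}
If $W$ is affine, a direct computation gives $\Psi\equiv 0$, so that $g_{n}\equiv 0$. The proof then works with $3/10$ in place of $1/3$, and shows that solutions bounded in $\HH^{23/20}$ conserve energy. Since $23/20<7/6$, this family has to be excluded from Theorem~\ref{thm:main}.
\end{rmk}

\step{Weak-strong uniqueness}

By Theorem~\ref{thm:rigid}, $u$ and $v$ have the same constant energy. We can thus use the classical relative energy method~\cite{Dafermos}. Let $\sigma$ and $c$ refer to $u$, and let $\phi:=v-u$. We set
\begin{gather*}
\mathcal{D}:=|\phi'|^{2}+|A^{1/2}\phi|^{2},
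\qquad
\Pi:=\langle u',\phi'\rangle+c\langle Au,\phi\rangle,
\\
\varrho:=|A^{1/2}v|^{2}-\sigma=2\langle Au,\phi\rangle+|A^{1/2}\phi|^{2}.
\end{gather*}
Then $\varrho^{2}=O(\mathcal{D})$, and also $\varrho^{2}=O(|\phi|^{2}+\mathcal{D}^{2})$. The equality of the energies reads
\begin{equation}
|\phi'|^{2}+c|A^{1/2}\phi|^{2}+2\Pi=O(\varrho^{2}).
\nonumber
\end{equation}
The regularity of $u$ allows us to differentiate $\Pi$ component by component. We find
\begin{equation}
\Pi'=m'(\sigma)\sigma'\langle Au,\phi\rangle-\big(m(\sigma+\varrho)-c\big)\left(\tfrac{1}{2}\sigma'+\langle A^{1/2}u',A^{1/2}\phi\rangle\right)=O(\mathcal{D}),
\nonumber
\end{equation}
because the terms of first order in $\phi$ cancel. Since $\Pi(0)=0$ and $|\phi(t)|^{2}\leq T\int_{0}^{t}\mathcal{D}$, it follows that $\mathcal{D}(t)\leq C\int_{0}^{t}\mathcal{D}+C\mathcal{D}(t)^{2}$. The function $\mathcal{D}$ is continuous and vanishes at $t=0$. By Gronwall's lemma it vanishes as long as $C\mathcal{D}\leq 1/2$, and hence on all of $[0,T]$.
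\qed

\section{Proof of Theorem~\ref{thm:flex}}\label{sec:flex}

We treat the two statements together. For statement~(2) we take $\bar u=0$ and an arbitrary $T>1$, and in that case no estimate depends on $T$.

\step{Frequencies and constants}

Let $I$ be a compact interval on which $W'W''\neq 0$, and which is a neighborhood in $[0,+\infty)$ of the range of $\bar\sigma$. Our solutions will satisfy $\sigma\in I$. We can therefore modify $m$ outside $I$, and assume that $m$, $1/m$ and the first three derivatives of $m$ are bounded. Let $\rho$ be a positive $C^{1}$ function, with $\rho$, $1/\rho$ and $\rho'$ bounded and $\rho'$ Lipschitz continuous, that equals $4/|W'|$ on $I$. Let $\sg=\pm1$ be the sign of $m'$ on $I$. Then
\begin{equation}
\frac{m'}{8m}=\sg\,\frac{\sqrt{m}}{\rho}
\qquad\text{on }I.
\label{rho}
\end{equation}
We choose $\theta_{*}\in\{0,\pi/2\}$ such that $\sg W''\cos(2\theta_{*})<0$ on $I$, and we introduce the positive $C^{1}$ functions of time
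\begin{equation}
a:=\frac{\sqrt{m(\bar\sigma)}}{\rho(\bar\sigma)},
\qquad
b:=\frac{2^{-\alpha}}{8}\,|W''(\bar\sigma)|\,\rho(\bar\sigma)^{3}.
\nonumber
\end{equation}
The three scales of the problem are
\begin{equation}
\ep_{j}:=2^{-\alpha j},
\qquad
\omega_{j}:=2^{j}\ep_{j}^{3/2},
\qquad
\Gamma_{j}:=2^{j}\ep_{j}^{3}.
\nonumber
\end{equation}
They will measure the energy of the $j$-th mode, the rate of its pendulum motion, and the flux that it can carry. Since $\alpha<1/3$, we have $q:=\Gamma_{j-1}/\Gamma_{j}=2^{3\alpha-1}<1$. For the same reason there exists $\kappa\in(1/2,1)$ with
\begin{equation}
(1-\alpha)\kappa<1-2\alpha.
\label{kappa}
\end{equation}

By (\ref{hp:gaps}), for every large $j$ there is a vector $f_{j}$ of the basis whose frequency $\lambda_{j}$ is within $O(2^{2j/3})$ of $2^{j}/(1+\sg\ep_{j})$. We define $d_{j}$ by
\begin{equation}
2^{j}=\lambda_{j}(1+\sg d_{j}),
\qquad\text{so that}\qquad
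d_{j}/\ep_{j}\to 1.
\label{detuning}
\end{equation}

\step{The truncated system}

We fix large integers $J<N$, and we consider $u=u_{\flat}+\sum_{j=J}^{N}v_{j}f_{j}$. Here $u_{\flat}$ has the same initial data as $\bar u$, and lies in the span of the eigenvectors involved in $\bar u$. With $c=m(\sigma)$ and $\sigma=|A^{1/2}u|^{2}$, the equations are
\begin{equation}
u_{\flat}''+cAu_{\flat}=0,
\qquad
v_{j}'=\pi_{j}-\nu_{j}v_{j},
\qquad
\pi_{j}'=-c\lambda_{j}^{2}v_{j}-\nu_{j}\pi_{j}.
\label{system}
\end{equation}
We take $\nu_{j}=0$ for $j<N$. The coefficient $\nu_{N}$, defined in (\ref{control}) below, imitates the missing modes and disappears as $N\to+\infty$.

We set $x_{j}=\lambda_{j}^{2}v_{j}^{2}$, $y_{j}=\lambda_{j}^{2}v_{j}\pi_{j}$, $z_{j}=\pi_{j}^{2}$, and $E=|u_{\flat}'|^{2}+\sum z_{j}+M(\sigma)$. For $0\leq j\leq N$ we set
\begin{equation}
X_{j}:=|A^{1/2}u_{\flat}|^{2}+\sum_{J\leq i\leq j}x_{i},
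\qquad
r_{j}:=\sigma-X_{j},
\nonumber
\end{equation}
where the sum is empty if $j<J$. For $J\leq j\leq N$ we set $c_{j}:=m(X_{j-1})$, and we introduce polar coordinates by
\begin{equation}
\lambda_{j}v_{j}=c_{j}^{-1/4}\sqrt{p_{j}}\cos\theta_{j},
\qquad
\pi_{j}=-c_{j}^{1/4}\sqrt{p_{j}}\sin\theta_{j}.
\nonumber
\end{equation}
This change of variables is triangular, because $c_{j}$ depends only on lower modes. With $\varphi_{j}:=2\theta_{j}$ we have
\begin{equation}
x_{j}=\frac{p_{j}(1+\cos\varphi_{j})}{2\sqrt{c_{j}}},
\qquad
y_{j}=-\frac{\lambda_{j}p_{j}\sin\varphi_{j}}{2},
\qquad
z_{j}=\frac{\sqrt{c_{j}}\,p_{j}(1-\cos\varphi_{j})}{2},
\label{polar}
\end{equation}
and the equations become
\begin{align}
\theta_{j}'&=\lambda_{j}\sqrt{c_{j}}+\frac{\lambda_{j}(c-c_{j})}{2\sqrt{c_{j}}}(1+\cos\varphi_{j})-\frac{c_{j}'}{4c_{j}}\sin\varphi_{j},
\label{theta}\\
p_{j}'&=\left(\frac{\lambda_{j}(c-c_{j})}{\sqrt{c_{j}}}\sin\varphi_{j}+\frac{c_{j}'}{2c_{j}}\cos\varphi_{j}-2\nu_{j}\right)p_{j}.
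\label{p}
\end{align}

Let $\tau(t):=\int_{0}^{t}\sqrt{c}$. The deviation from exact resonance is measured by
\begin{equation}
\xi_{j}:=\theta_{j}-2^{j}\tau-\theta_{*},
\qquad
\eta_{j}:=\sg\,\ep_{j}^{-3/2}\left(p_{j}-d_{j}\,\rho(X_{\lfloor\kappa j\rfloor})\right).
\nonumber
\end{equation}
We set $\xi_{N+1}:=0$, and we close the system with
\begin{equation}
\nu_{N}:=-\frac{\sg\,b\,\Gamma_{N}\sin(4\xi_{N})}{2p_{N}}.
\label{control}
\end{equation}
Finally, with $D_{J}:=4$ and $D_{j}:=4+2q$ for $j>J$, we set
\begin{equation}
U_{j}:=\xi_{j}+\sqrt{\frac{a}{bD_{j}}}\,\eta_{j},
\qquad
S_{j}:=\xi_{j}-\sqrt{\frac{a}{bD_{j}}}\,\eta_{j}.
\nonumber
\end{equation}
These will be the unstable and the stable coordinates.

\step{Basic estimates}

Let $\delta\in(0,1)$ be a constant, to be chosen later depending only on $\alpha$. We consider any solution on an interval $[0,t_{*}]$, with $t_{*}\leq T$, such that
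\begin{equation}
|U_{j}|\leq\delta
\quad\text{and}\quad
|S_{j}|\leq\delta
\qquad\text{for }J\leq j\leq N.
\label{box}
\end{equation}
The symbols $O$ and $o$ refer to $J\to+\infty$. They are uniform with respect to $j$, $N$, $t$, $t_{*}$ and the solution.

By (\ref{box}), $\xi_{j}$ and $\eta_{j}$ are bounded and $p_{j}$ is comparable with $\ep_{j}$. Hence $r_{j}=O(\min\{\ep_{j},\ep_{J}\})$. Gronwall's lemma for the finite dimensional component gives $u_{\flat}=\bar u+O(\ep_{J})$ in $C^{1}$. In particular $X_{J-1}'$ and $X_{J-1}''$ are bounded, and
\begin{equation}
X_{j}=\bar\sigma+O(\ep_{J})\in I,
\qquad
p_{j}=\ep_{j}\big(\rho(\bar\sigma)+o(1)\big).
\label{basic1}
\end{equation}
We also have $c-c_{j}=O(\ep_{j})$ and $\nu_{N}=O(2^{N}\ep_{N}^{2})$. From (\ref{detuning}) and (\ref{polar})--(\ref{p}) we deduce that
\begin{equation}
X_{j}'=O(2^{j}\ep_{j}),
\qquad
\varphi_{j}'=2^{j+1}\sqrt{c}+O(2^{j}\ep_{j}),
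\qquad
p_{j}'=O(2^{j}\ep_{j}^{2}).
\label{basic2}
\end{equation}
The estimate for $X_{j}'$ holds for all $0\leq j\leq N$.

\step{The flux across one level}

For two components with frequencies $\lambda_{i}<\lambda_{k}$ we set
\begin{equation}
Q_{ik}:=\frac{y_{i}y_{k}-\frac{1}{2}\lambda_{i}^{2}(z_{i}x_{k}+x_{i}z_{k})}{\lambda_{k}^{2}-\lambda_{i}^{2}}.
\nonumber
\end{equation}
Let $\zeta:=z-cx$. In the absence of $\nu_{N}$, equations (\ref{xyz}) give
\begin{equation}
(y_{i}y_{k})'=\lambda_{i}^{2}\zeta_{i}y_{k}+\lambda_{k}^{2}y_{i}\zeta_{k},
\qquad
(z_{i}x_{k}+x_{i}z_{k})'=2\zeta_{i}y_{k}+2y_{i}\zeta_{k}.
\nonumber
\end{equation}
Taking $\nu_{N}$ into account, we get $Q_{ik}'=y_{i}\zeta_{k}-2\nu_{k}Q_{ik}$. For $J-1\leq j<N$ we can therefore apply Lemma~\ref{lem:flux} with
\begin{equation}
X=X_{j},\qquad
K^{+}=\sum_{k>j}z_{k},\qquad
Q=Q_{j}:=\sum_{i\leq j<k}Q_{ik},\qquad
f=4\nu_{N}\sum_{i\leq j}Q_{iN}.
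\nonumber
\end{equation}
In these sums $i$ also runs over the components of $u_{\flat}$. We call $w_{j}$, $P_{j}$, $g_{j}$ the resulting functions.

We have $Q_{ik}=O(2^{i-k}\ep_{i}\ep_{k})$ for $i\geq J$, and $Q_{ik}=O(2^{-k}\ep_{k})$ for the components of $u_{\flat}$. Hence $Q_{j}=O(\ep_{j}^{2})$ and $f=O(2^{j}\ep_{j}\ep_{N}^{3})$. Since $p_{k}=\sqrt{c_{k}}\,x_{k}+z_{k}/\sqrt{c_{k}}$, and by (\ref{Psi}), we obtain
\begin{gather}
P_{j}=\sum_{k>j}p_{k}+O(\ep_{j}^{2}),
\label{P}\\
g_{j}=W''(X_{j})\,X_{j}'\left(2Q_{j}+m(X_{j})r_{j}^{2}\right)+O(\Gamma_{j}\ep_{j}).
\label{g}
\end{gather}
At the bottom level $X_{J-1}'=O(1)$ and $f=O(\ep_{N}^{3})$, so that $g_{J-1}=O(\ep_{J}^{2})$.

At the top level we set $w_{N}:=W(\sigma)$, $P_{N}:=0$ and $g_{N}:=w_{N}E'$. From (\ref{system}) we find $E'=-2\nu_{N}(z_{N}+cx_{N})$, and so by (\ref{control})
\begin{equation}
g_{N}=\sg\,b\,\Gamma_{N}\sin(4\xi_{N})\big(1+O(\ep_{N})\big).
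\label{gN}
\end{equation}
Thus for all $J-1\leq j\leq N$ we have $g_{j}=O(\Gamma_{j})$ and
\begin{equation}
P_{j}'=w_{j}E'-g_{j}.
\label{P'}
\end{equation}

We extend the sequence $(w_{n},P_{n},g_{n})$ as a constant for $n\leq J-1$ and for $n\geq N$. Since $\alpha\geq 3/10$, Lemma~\ref{lem:boot} applies with a uniform constant $C_{0}$. So $E$ is uniformly H\"older continuous with exponent $3/4$. Given $j$, we extend $E$ by constants outside $[0,t_{*}]$, and we call $\widehat{E}$ its mollification at scale $2^{-j}$. Since $2\alpha<3/4$, we obtain
\begin{equation}
E-\widehat{E}=O(2^{-3j/4})=o(\ep_{j}^{2}),
\qquad
\widehat{E}'=O(2^{j/4})=o(2^{j}\ep_{j}^{2}).
\label{Ehat}
\end{equation}

\step{Oscillating terms}

For $J\leq j\leq N$ we write $F\simeq\widetilde{F}$ to mean that
\begin{equation}
F-\widetilde{F}=R+Z'
\qquad\text{with}\qquad
R=o(\omega_{j}),\quad Z=o(1).
\nonumber
\end{equation}
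This relation is preserved under multiplication by a function that is bounded in $C^{1}$.

We shall use the following integration by parts. Let $L\geq 0$ be fixed, let $|n|\geq 2^{j-L}$, and assume that
\begin{equation}
\Phi'=n\sqrt{c}+O(|n|\ep_{j}),
\qquad
B=O(K),
\qquad
B'=O(K|n|\ep_{j}).
\nonumber
\end{equation}
Then, with constants that may depend on $L$,
\begin{equation}
Be^{\mathrm{i}\Phi}=R+Z'
\qquad\text{with}\qquad
R=O(K\ep_{j}),\quad Z=O(K/|n|).
\label{osc}
\end{equation}
To see this, differentiate $Z:=Be^{\mathrm{i}\Phi}/(\mathrm{i}n\sqrt{c_{j}})$ and recall that $c-c_{j}=O(\ep_{j})$ and $c_{j}'=O(2^{j}\ep_{j})$.

\step{The equation for the phases}

We claim that
\begin{equation}
\xi_{j}'\simeq\omega_{j}\,a\,\eta_{j}.
\label{eq:xi}
\end{equation}

Let $B_{j}:=m'(X_{j-1})/(4c_{j})$, so that $B_{j}=O(1)$ and $B_{j}'=O(2^{j}\ep_{j})$. We insert (\ref{polar}) and $c-c_{j}=m'(X_{j-1})\sum_{k\geq j}x_{k}+O(\ep_{j}^{2})$ into (\ref{theta}), and we find
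\begin{align}
\theta_{j}'=\lambda_{j}\sqrt{c}
&+\lambda_{j}B_{j}\Big(\sum_{k\geq j}p_{k}+\sum_{k\geq j}p_{k}\cos\varphi_{k}\Big)\cos\varphi_{j}
\nonumber\\
&+B_{j}\Big(\sum_{J\leq i<j}\lambda_{i}p_{i}\sin\varphi_{i}-X_{J-1}'\Big)\sin\varphi_{j}+O(2^{j}\ep_{j}^{2}).
\label{theta2}
\end{align}
By (\ref{P}) and (\ref{Ehat}), we can replace $\sum_{k\geq j}p_{k}$ by $\widehat{P}:=P_{j-1}-w_{j-1}(E-\widehat{E})$ without changing the size of the remainder. The advantage is that $\widehat{P}$ varies slowly. Indeed, by (\ref{P'}),
\begin{equation}
\widehat{P}'=w_{j-1}\widehat{E}'-w_{j-1}'(E-\widehat{E})-g_{j-1}=O(2^{j}\ep_{j}^{2}).
\nonumber
\end{equation}

Now we expand the trigonometric products in (\ref{theta2}). The only non-oscillating term is $\lambda_{j}B_{j}p_{j}/2$. The other terms have phases $\varphi_{j}$, $2\varphi_{j}$, $\varphi_{j}\pm\varphi_{i}$ or $\varphi_{k}\pm\varphi_{j}$, with $i<j<k$. In all cases $|n|\geq 2^{j}$, and in the last case $|n|\geq 2^{k}$. By (\ref{basic2}) we can apply (\ref{osc}) to each of them, with the following values of $K$:
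\begin{itemize}
\item $K=2^{j}\ep_{j}$ for the phases $\varphi_{j}$ and $2\varphi_{j}$,
\item $K=2^{i}\ep_{i}$ for the phases $\varphi_{j}\pm\varphi_{i}$,
\item $K=2^{j}\ep_{k}$ for the phases $\varphi_{k}\pm\varphi_{j}$.
\end{itemize}
The sum of these values is $O(2^{j}\ep_{j})$. So in total $R=O(2^{j}\ep_{j}^{2})=o(\omega_{j})$ and $Z=O(\ep_{j})$. Recalling (\ref{rho}) and (\ref{detuning}), we conclude that
\begin{equation}
\xi_{j}'=\theta_{j}'-2^{j}\sqrt{c}\simeq\sg\lambda_{j}\sqrt{c}\left(\frac{p_{j}}{\rho(X_{j-1})}-d_{j}\right).
\nonumber
\end{equation}
Finally, $X_{j-1}-X_{\lfloor\kappa j\rfloor}=O(\ep_{j}^{\kappa})=o(\ep_{j}^{1/2})$ because $\kappa>1/2$. Together with (\ref{basic1}), this proves (\ref{eq:xi}).

\step{The resonant part of the flux}

We claim that for $J\leq j\leq N$
\begin{equation}
\ep_{j}^{-3/2}g_{j}\simeq\sg\,\omega_{j}\,b\,\sin(4\xi_{j}-2\xi_{j+1}).
\label{eq:g}
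\end{equation}
For $j=N$ this follows from (\ref{gN}), so let $j<N$.

We fix an integer $L\geq 1$. In $X_{j}'$, $r_{j}$ and $Q_{j}$ we discard all terms that involve $u_{\flat}$ or an index outside $[j-L,j+L]$. The sums are dominated by geometric series, so this changes (\ref{g}) by at most $C2^{-\alpha L}\Gamma_{j}+o(\Gamma_{j})$, with $C$ independent of $L$. In the remaining terms we use (\ref{polar}), and we replace each $\lambda_{i}$ by $2^{i}$ and each $c_{i}$ by $c_{j}$. For fixed $L$ this costs $o(\Gamma_{j})$. After these changes
\begin{gather*}
X_{j}'=-\sum_{l\leq j}2^{l}p_{l}\sin\varphi_{l},
\qquad
r_{j}=\sum_{k>j}\frac{p_{k}(1+\cos\varphi_{k})}{2\sqrt{c_{j}}},
\\
Q_{ik}=\frac{2^{i}p_{i}p_{k}}{4(4^{k}-4^{i})}\left(2^{k}\sin\varphi_{i}\sin\varphi_{k}+2^{i}\cos\varphi_{i}\cos\varphi_{k}-2^{i}\right).
\end{gather*}
So (\ref{g}) becomes a finite sum of terms $Be^{\mathrm{i}\Phi}$, in which $\Phi$ is an integer combination of at most three phases. The corresponding number $n$ is an integer multiple of $2^{j-L}$. When $n\neq 0$ we apply (\ref{osc}) with $K=\Gamma_{j}$, and we get $R=O(\Gamma_{j}\ep_{j})$ and $Z=O(\ep_{j}^{3})$. After multiplication by $\ep_{j}^{-3/2}$, these are $o(\omega_{j})$ and $o(1)$.

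It remains to find the terms with $n=0$. There are none in $X_{j}'r_{j}^{2}$, because $2^{l}$ with $l\leq j$ is not a multiple of $2^{j+1}$. In $X_{j}'Q_{j}$ we need $\pm2^{l}\pm2^{i}\pm2^{k}=0$ with $l,i\leq j<k$. This forces $l=i=j$ and $k=j+1$. The corresponding part of $2X_{j}'Q_{j}$ is contained in
\begin{equation}
-\frac{2^{j}p_{j}^{2}p_{j+1}}{6}\,\sin\varphi_{j}\left(2\sin\varphi_{j}\sin\varphi_{j+1}+\cos\varphi_{j}\cos\varphi_{j+1}\right).
\nonumber
\end{equation}
The trigonometric factor equals $(1-\cos2\varphi_{j})\sin\varphi_{j+1}+\frac{1}{2}\sin2\varphi_{j}\cos\varphi_{j+1}$, and its part with $n=0$ is $-\frac{3}{4}\sin(\varphi_{j+1}-2\varphi_{j})$. Therefore the resonant part of $g_{j}$ is
\begin{equation}
\tfrac{1}{8}\,W''(X_{j})\,2^{j}p_{j}^{2}p_{j+1}\sin(\varphi_{j+1}-2\varphi_{j}).
\nonumber
\end{equation}
Now $\varphi_{j+1}-2\varphi_{j}=2\xi_{j+1}-4\xi_{j}-2\theta_{*}$. By (\ref{basic1}) and the choice of $\theta_{*}$, the last expression equals $\sg\,b\,\Gamma_{j}\sin(4\xi_{j}-2\xi_{j+1})+o(\Gamma_{j})$. Letting $L\to+\infty$ slowly enough as $J\to+\infty$, we obtain (\ref{eq:g}).

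\step{The equation for the amplitudes}

We claim that
\begin{equation}
\eta_{j}'\simeq\omega_{j}\,b\,\big[\sin(4\xi_{j}-2\xi_{j+1})-q\sin(4\xi_{j-1}-2\xi_{j})\big],
\label{eq:eta}
\end{equation}
where the second sine is absent if $j=J$.

By (\ref{P}), $p_{j}$ differs from $P_{j-1}-P_{j}$ by a $C^{1}$ function of size $O(\ep_{j}^{2})$. Let $h:=w_{j-1}-w_{j}$, so that $h=O(\ep_{j})$ and $h'=O(2^{j}\ep_{j})$. From (\ref{P'}) we get
\begin{equation}
(P_{j-1}-P_{j})'=g_{j}-g_{j-1}+h\widehat{E}'-h'(E-\widehat{E})+\big(h(E-\widehat{E})\big)'.
\nonumber
\end{equation}
By (\ref{Ehat}), the third and fourth terms are $o(\Gamma_{j})$, and the last one is the derivative of a function of size $o(\ep_{j}^{3})$. Moreover, by (\ref{basic2}) and (\ref{kappa}),
\begin{equation}
\big(d_{j}\,\rho(X_{\lfloor\kappa j\rfloor})\big)'=O\big(\ep_{j}2^{(1-\alpha)\kappa j}\big)=o(\Gamma_{j}).
\nonumber
\end{equation}
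Hence $\eta_{j}'\simeq\sg\,\ep_{j}^{-3/2}(g_{j}-g_{j-1})$. At this point (\ref{eq:eta}) follows from (\ref{eq:g}) and from $g_{J-1}=o(\Gamma_{J})$.

\step{Hyperbolicity}

We write the square bracket in (\ref{eq:eta}) as $D_{j}(\xi_{j}-\mathcal{N}_{j})$. Up to cubic terms, $\mathcal{N}_{j}$ equals $(2\xi_{j+1}+4q\xi_{j-1})/(4+2q)$ if $j>J$, and $\xi_{J+1}/2$ if $j=J$. Since $q<1$, we have $(2+4q)/(4+2q)<1$. We can therefore fix $\delta\in(0,1)$ and $q_{1}\in(0,1)$, depending only on $\alpha$, in such a way that (\ref{box}) implies
\begin{equation}
|\mathcal{N}_{j}|\leq q_{1}\max_{i}|\xi_{i}|\leq q_{1}\delta.
\label{N}
\end{equation}
Let $\Omega_{j}:=\omega_{j}\sqrt{abD_{j}}$. Equations (\ref{eq:xi}) and (\ref{eq:eta}) give $U_{j}'\simeq\Omega_{j}(U_{j}-\mathcal{N}_{j})$ and $S_{j}'\simeq-\Omega_{j}(S_{j}-\mathcal{N}_{j})$. In other words, there are functions $\widetilde{U}_{j}=U_{j}+o(1)$ and $\widetilde{S}_{j}=S_{j}+o(1)$ such that
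\begin{equation}
\widetilde{U}_{j}'=\Omega_{j}\big(\widetilde{U}_{j}-\mathcal{N}_{j}+o(1)\big),
\qquad
\widetilde{S}_{j}'=-\Omega_{j}\big(\widetilde{S}_{j}-\mathcal{N}_{j}+o(1)\big).
\label{US}
\end{equation}

Let $\delta_{*}:=(1-q_{1})\delta/8$ and $\delta_{k}:=q_{1}\delta+k\delta_{*}$, so that $\delta_{8}=\delta$. We take $J$ so large that these four $o(1)$ terms are at most $\delta_{*}$ in absolute value. By (\ref{N}) and (\ref{US}), $|\widetilde{U}_{j}|$ increases whenever it exceeds $\delta_{1}$, and $|\widetilde{S}_{j}|$ decreases whenever it exceeds $\delta_{1}$. Therefore every solution that satisfies (\ref{box}) on $[0,t_{*}]$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $U_{j}(0)=\pm\delta_{6}$, then $\pm U_{j}(t_{*})>0$.
\item If $U_{j}(t_{*})=0$, then $|U_{j}|\leq\delta_{2}$ on $[0,t_{*}]$.
\item If $|S_{j}(0)|\leq\delta_{3}$, then $|S_{j}|\leq\delta_{5}$ on $[0,t_{*}]$.
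\end{enumerate}

\step{A trapped solution}

We show that the truncated system has a solution that satisfies (\ref{box}) on the whole of $[0,T]$, and in addition
\begin{equation}
S_{j}(0)=-\sg\delta_{3},
\qquad
U_{j}(T)=0,
\qquad
|U_{j}|\leq\delta_{2}
\qquad\text{for }J\leq j\leq N.
\label{trapped}
\end{equation}

We prescribe $S_{j}(0)=-\sg\delta_{3}$, and we let $U(0)$ vary in the cube $[-\delta_{6},\delta_{6}]^{N-J+1}$. This determines $\theta_{j}(0)$ and $p_{j}(0)$ continuously, by recursion on $j$. We regard the system as an autonomous one in the variables $(t,\tau,u_{\flat},u_{\flat}',\theta_{j},p_{j})$. Its vector field is locally Lipschitz continuous near the region (\ref{box}). We multiply this field by
\begin{equation}
\chi\Big(\max_{j}\max\{|U_{j}|,|S_{j}|\}\Big),
\nonumber
\end{equation}
where $\chi$ equals $1$ on $[0,\delta_{6}]$, vanishes on $[\delta,+\infty)$, and is affine in between. We follow the new flow for a time $T$.

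The points where the factor vanishes are equilibria, so they are never reached. Each trajectory is therefore a reparametrization of a solution to the original system that satisfies (\ref{box}) on some interval $[0,t_{*}]$, with $0<t_{*}\leq T$. The final value $U(t_{*})$ depends continuously on $U(0)$. By (a), its $j$-th component is positive on the face $U_{j}(0)=\delta_{6}$ and negative on the opposite face. The Poincar\'e--Miranda theorem~\cite{Miranda} states that a continuous map on a cube with this property has a zero. For that choice of $U(0)$, properties (b) and (c) show that the factor $\chi$ equals $1$ along the whole trajectory. Hence $t_{*}=T$, and (\ref{trapped}) holds.

\step{Passage to the limit}

We keep $J$ fixed and let $N\to+\infty$. For statement~(2) we also take $T=N$. As soon as $N>j$, the function $v_{j}$ solves $v_{j}''+c\lambda_{j}^{2}v_{j}=0$ with a bounded coefficient. Along a subsequence, $u_{\flat}$ and all the $v_{j}$ therefore converge in $C^{1}$ on compact time intervals. The uniform bound $x_{j}+z_{j}=O(\ep_{j})$ implies that $\sigma$, $c$ and $E$ converge uniformly on these intervals as well.

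The limit is thus a weak solution to (\ref{K}), with $\sigma\in I$, and it is $\alpha$-regular. As $J\to+\infty$ it tends to $\bar u$ in $\HH^{s}$, uniformly in time, for every $s<1+\alpha/2$. It remains to estimate the energy of the trapped solutions, uniformly in $N$. We set $\mathcal{A}:=\sum_{j=J}^{N}d_{j}$, which is comparable with $\ep_{J}$.

\step{Conclusion for statement (1)}

By (\ref{basic1}) and (\ref{P}) we have $P_{J-1}=\mathcal{A}\,(\rho(\bar\sigma)+o(1))$. We also know that $g_{J-1}=O(\ep_{J}^{2})$, and that $1/w_{J-1}=\sqrt{m(\bar\sigma)}+o(1)$ in $C^{1}$. By (\ref{P'}), $E'=(P_{J-1}'+g_{J-1})/w_{J-1}$. Integrating by parts we obtain
\begin{align*}
\frac{E(t)-E(0)}{\mathcal{A}}
&=\Big[\sqrt{m(\bar\sigma)}\,\rho(\bar\sigma)\Big]_{0}^{t}-\int_{0}^{t}\rho(\bar\sigma)\Big(\sqrt{m(\bar\sigma)}\Big)'\,dt'+o(1)\\
&=G(\bar\sigma(t))-G(\bar\sigma(0))+o(1).
\end{align*}
Letting first $N\to+\infty$ and then $J\to+\infty$ proves (\ref{th:profile}).

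\step{Conclusion for statement (2)}

Now $u_{\flat}=0$, so that $P_{J-1}=W(0)E$ and $X_{j}=O(\ep_{J})$. From (\ref{P}) and the definition of $\eta_{j}$ we get
\begin{equation}
W(0)E(t)=\rho(0)\mathcal{A}+\sum_{j=J}^{N}\ep_{j}^{3/2}\,\sg\,\eta_{j}(t)+O(\ep_{J}^{2}).
\label{E2}
\end{equation}
By (\ref{trapped}) we have $\sg(U_{j}(0)-S_{j}(0))\geq\delta_{*}$. Hence all the numbers $\sg\eta_{j}(0)$ are bounded from below by a positive constant.

On the other hand, let $\Delta(t)$ be the supremum of all $|U_{j}|$ and $|S_{j}|$ on $[t,T]$. By (\ref{N}), $|\mathcal{N}_{j}|\leq q_{1}\Delta(t)$ on this interval. We integrate the first equation in (\ref{US}) backward from $T$, and the second one forward from $t$. For every fixed $h>0$ this gives
\begin{equation}
\Delta(t+h)\leq q_{1}\Delta(t)+Ce^{-\omega_{J}h/C}+o(1)=q_{1}\Delta(t)+o(1).
\nonumber
\end{equation}
Iterating with $h=1/n$ we get $\Delta(1)\leq q_{1}^{n}\delta+o(1)$ for every fixed $n$, and therefore $\Delta(1)=o(1)$. Thus $\eta_{j}(t)=o(1)$ for $t\geq 1$. For large $J$, (\ref{E2}) then implies that
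\begin{equation}
E(t)\leq E(0)-\ep_{J}^{3/2}/C
\qquad\forall t\geq 1.
\nonumber
\end{equation}
This inequality passes to the limit as $N\to+\infty$. The energy of the resulting global solution is $O(\ep_{J})$, and it attains its maximum at some $t_{0}\in[0,1)$. The translated solution $u(t_{0}+t)$ has all the required properties.
\qed

\section{Final comments}\label{sec:final}

\step{Monotone dissipation}

The solutions in statement~(2) satisfy $E(t)\leq E(0)$, so the energy inequality in this form does not restore conservation below $7/6$. We do not claim that their energy is monotone. The oscillations of each mode modulate $\rho$, and the modes far above it respond by exchanging energy with infinite frequency in both directions. Our construction therefore does not determine the threshold for solutions with nonincreasing energy.

\step{Uniqueness}

The data of our counterexamples are themselves rough. They show that Theorem~\ref{thm:rigid} is optimal, but they do not show that $7/6$ is optimal in Corollary~\ref{cor:ws}.

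\step{Regular data}

We prove nothing here about blow-up from regular data, for which we refer to~\cite{GGroad,GGbilliards} in the forced case. In those papers energy moves to higher frequencies through successive heteroclinic transitions. In our chain all scales are active from the start, and the solution solves the unforced equation.

\end{document}
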